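\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\QQ{\mathbb Q}
\newcommand\FF{\mathbb F}
\newcommand\cK{\mathcal K}
\newcommand\vol{\operatorname{vol}}
\newcommand\dist{\operatorname{dist}}
\newcommand\supp{\operatorname{supp}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\SL{\operatorname{SL}}
\newcommand\SO{\operatorname{SO}}
\newcommand\Spin{\operatorname{Spin}}

\begin{document}
\title[The Oppenheim conjecture in almost primes]{Sifting the solutions of
quadratic inequalities: the Oppenheim conjecture in almost primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

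\begin{abstract}
By a theorem of Margulis, an irrational nondegenerate indefinite quadratic form
$Q$ in $n\ge3$ variables takes a dense set of values on $\ZZ^n$. We show that the
variables can be confined to almost primes, with no Diophantine condition on $Q$.
Uniform spectral gaps are used to carry the effective equidistribution theorems of
Lindenstrauss--Mohammadi--Wang--Yang and Lin to all congruence covers at once.
We obtain
\begin{enumerate}
\item Density of the values of $Q$ at vectors whose coordinates have at most $r$
prime factors, where $r$ is an absolute constant,
\item Density of the translates of $Q$ by almost prime points of $\SL_n(\ZZ)$ among
the forms of the same determinant and signature,
\item A lower bound of order $T^{n-2}/(\log T)^n$, for all large $T$, on the number
of almost prime vectors of norm at most $T$ with value in a given interval.
\end{enumerate}
\end{abstract}

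\maketitle

\section{Introduction and statement of results}

In this paper $Q$ always stands for a nondegenerate indefinite real quadratic form
in $n\ge3$ variables which is \emph{irrational}, that is, not a multiple of a form
with rational coefficients. We write $\Omega(m)$ for the number of prime factors of
an integer $m$, counted with multiplicity, and put $\Omega(0)=\infty$. A vector is
called \emph{positive} if all its coordinates are positive.

\subsection{Almost prime solutions of quadratic inequalities}

The Oppenheim conjecture, proved by Margulis \cite{Ma}, says that $Q(\ZZ^n)$ is
dense in $\RR$. Does this remain true when the variables are primes or, failing
that, have a bounded number of prime factors?

For diagonal forms in at least five variables, the circle method produces prime
solutions \cite{Sc,Va}. For diagonal ternary forms there are results on average,
either over the target \cite{Ha} or over one coefficient \cite{GK}. The analogous
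question for an equation given by an integral form is a basic case of the affine
sieve \cite{BGS,LS}. There the solutions are supplied by the integral orthogonal
group, which for an irrational form is typically finite. We know of no earlier
result covering all irrational forms, even among the diagonal ternary ones.

Our first theorem answers the almost prime question in every dimension.

\begin{theorem}\label{th:main}
There are absolute constants $r\ge1$ and $\varepsilon>0$ such that for every $Q$ and
every $\xi\in\RR$, infinitely many $x\in\ZZ^n$ satisfy
$$
|Q(x)-\xi|<\|x\|^{-\varepsilon}\quad\hbox{and}\quad
\Omega(x_i)\le r\ \hbox{ for } i=1,\dots,n.
$$
If $Q$ vanishes at a positive real vector, then $x$ can be taken positive.
\end{theorem}

\begin{example}
For every irrational $\alpha>0$, the numbers $x^2+y^2-\alpha z^2$, where $x,y,z$ are
natural numbers with at most $r$ prime factors each, are dense in $\RR$.
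\end{example}

\begin{remark}
The values of $r$ and $\varepsilon$ depend on the constants in the case $n=3$ of
Theorem \ref{th:equi} below, and we have not computed them. The method does not
reach prime variables.
\end{remark}

\subsection{Dense orbits of forms}

Dani and Margulis \cite{DM1} showed that the forms $Q\circ\gamma$ with
$\gamma\in\SL_n(\ZZ)$ are dense among the real forms with the determinant and
signature of $Q$. Nevo and Sarnak \cite{NS} showed that a polynomial on $\SL_n(\ZZ)$
takes many almost prime values. Their count does not see the sparse set of $\gamma$
for which $Q\circ\gamma$ stays bounded. Nevertheless the two conclusions can be
achieved together.

\begin{theorem}\label{th:orbit}
Let $f$ be an integral polynomial in the matrix entries whose values on $\SL_n(\ZZ)$
have no common prime factor. There are $r=r(n,\deg f)$ and
$\varepsilon=\varepsilon(n)>0$ such that for every $Q$, and every real form $Q^*$ of
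the same determinant and signature, infinitely many $\gamma\in\SL_n(\ZZ)$ satisfy
$$
\|Q\circ\gamma-Q^*\|<\|\gamma\|^{-\varepsilon}\quad\hbox{and}\quad
\Omega(f(\gamma))\le r.
$$
\end{theorem}

\begin{example}
Let $f$ be the product of all principal minors, which equals $1$ at the identity.
We obtain bases of $\ZZ^n$ whose Gram matrices for $Q$ converge to the matrix of
$Q^*$, and whose coordinate matrices have only almost prime principal minors.
\end{example}

\subsection{The number of almost prime solutions}

Let $I$ be a nonempty open interval. By \cite{DM2}, there are $\gg T^{n-2}$ vectors
$x\in\ZZ^n$ with $\|x\|\le T$ and $Q(x)\in I$ for all large $T$; see \cite{EMM} for
asymptotic formulas. We show that passing to almost primes costs at most one
logarithm for each variable.

\begin{theorem}\label{th:count}
There is $r=r(n)$ such that for every $Q$, every $I$, and all $T\ge T_0(Q,I)$,
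$$
\left|\left\{x\in\ZZ^n:\ \|x\|\le T,\ Q(x)\in I,\
\Omega(x_1\cdots x_n)\le r\right\}\right|\gg_{Q,I}\frac{T^{n-2}}{(\log T)^n}.
$$
If $Q$ vanishes at a positive real vector, the bound holds for positive $x$ alone.
\end{theorem}

The theorem includes Liouville forms, such as $x^2+y^2-\alpha z^2$ with
$\alpha=\sum_j10^{-j!}$. For these there are long ranges of $T$ in which Theorem
\ref{th:equi} gives no power saving in $T$, and a separate argument is needed.

\subsection{The underlying equidistribution theorem}\label{sec:tools}

Let $G=\SL_n(\RR)$, $\Gamma=\SL_n(\ZZ)$ and $X=G/\Gamma$, with Haar measure
normalised by $\vol(X)=1$ and with the metric induced by a right-invariant
Riemannian metric on $G$. Let $\Gamma(q)$ be the principal congruence subgroup of
level $q$. For $v=(v_1,v',v_n)\in\RR\times\RR^{n-2}\times\RR$, put
$$
Q_0(v)=2v_1v_n-[v',v'],\qquad Q_g=Q_0\circ g,\qquad H=\SO(Q_0)^\circ,
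$$
where $[\cdot,\cdot]$ is a diagonal bilinear form with entries $\pm1$, chosen so
that $Q_0$ has the signature of $Q$. After scaling $Q$, we may assume that $Q=Q_g$
with $g\in G$. For $t\in\RR$ and $s\in\RR^{n-2}$, the group $H$ contains the maps
$$
a_tv=(e^tv_1,v',e^{-t}v_n),\qquad
u_sv=\left(v_1+[s,v']+\tfrac12[s,s]v_n,\ v'+v_ns,\ v_n\right),
$$
and $a_tu_sa_{-t}=u_{e^ts}$. Let $B\subset\RR^{n-2}$ be the closed ball corresponding
to the unit ball in the Lie algebra of $\{u_s\}$, and normalise $ds$ so that $B$ has
measure one.

An orbit $Hg'\Gamma$ is \emph{periodic} if it has finite volume. By the Borel density
theorem, $Q_{g'}$ is then a multiple of an integral form $Q'$. In this situation we
call $\Delta\subset H\cap g'\Gamma g'^{-1}$ a \emph{congruence lattice} if
$g'^{-1}\Delta g'$ is a group containing the image of a congruence subgroup of
$\Spin(Q')(\QQ)$.

For a function on $G$, on $H$, or on one of their quotients, $\|\cdot\|_k$ is the
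largest supremum norm of its derivatives of order at most $k$. These are taken with
respect to left translations and a fixed basis of the Lie algebra. All exponents
depend only on $n$ (and on $\deg f$, where a general $f$ occurs), and $C$ denotes an
exponent that may change from line to line. Implied constants may also depend on $g$,
on $f$, and on the compact sets and test functions that have been fixed.

Our main input is the following theorem. It is due to Lindenstrauss, Mohammadi, Wang
and Yang \cite[Th.~1.1]{LMWY} for $n=3$, and to Lin \cite[Th.~1.1 and \S1.1]{Lin} for
all $n\ge3$.

\begin{theorem}[\cite{LMWY,Lin}]\label{th:equi}
There are $A,k\ge1$ and $\kappa\in(0,1)$ with the following property. Let
$\cK\subset G$ be compact, let $R$ be large in terms of $\cK$, and let $e^t\ge R^A$.
Then every $x\in\cK\Gamma\subset X$ satisfies at least one of the following.
\begin{enumerate}
\item[(i)] For every smooth $\varphi$ on $X$ supported in $\cK\Gamma$,
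$$
\int_B\varphi(a_tu_sx)\,ds=\int_X\varphi+O(\|\varphi\|_kR^{-\kappa}).
$$
\item[(ii)] There is $y\in X$ with $\vol(Hy)\le R$ and $d(x,y)\le e^{-t/A}$.
\end{enumerate}
\end{theorem}

We also need two uniform spectral gaps. After increasing $k$, there is
$\theta\in(0,1)$ such that for real smooth $\varphi,\varphi'$, with $\varphi$ of mean
zero,
\begin{align}
|\langle\varphi\circ u_s,\varphi'\rangle|&\ll(1+|s|)^{-\theta}\|\varphi\|_k\|\varphi'\|_k
&&\hbox{on every } G/\Gamma(q),\label{eq:mixG}\\
|\langle\varphi\circ a_t,\varphi'\rangle|&\ll e^{-\theta|t|}\|\varphi\|_k\|\varphi'\|_k
&&\hbox{on every } H/\Delta.\label{eq:mixH}
\end{align}
Here the measures have mass one, $\Delta$ is a congruence lattice, and the constants
depend only on $n$. The first bound is the quantitative property (T) of $G$
\cite{Oh}. The second is property $(\tau)$ \cite{Cl}, which is uniform in the
rational structure \cite[\S4]{EMMV}. If $\Spin(Q')$ is not $\QQ$-simple, one applies
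it to the two factors, to both of which $a_t$ projects nontrivially.

Finally, we use the fundamental lemma of the sieve \cite[Lem.~6.8]{FI}.

\begin{lemma}\label{l:sieve}
Given $C_0\ge2$, there is $\sigma\ge1$ with the following property. For $z\ge2$ and a
set $\mathcal P$ of primes less than $z$, there are $\lambda^\pm_d\in[-1,1]$,
supported on the square-free $d\le z^\sigma$ composed of primes in $\mathcal P$, such
that
$$
\sum_{d|m}\lambda_d^-\le\mathbf 1[\,p\nmid m\hbox{ for all }p\in\mathcal P\,]
\le\sum_{d|m}\lambda_d^+\qquad(m\in\ZZ),
$$
and, whenever $0\le\beta_p\le\min(C_0/p,1-1/C_0)$,
$$
\sum_d\lambda_d^-\prod_{p|d}\beta_p\ge\frac12\prod_{p\in\mathcal P}(1-\beta_p),\qquad
\sum_d\lambda_d^+\prod_{p|d}\beta_p\le2\prod_{p\in\mathcal P}(1-\beta_p).
$$
\end{lemma}

The plan of sifting in the group by means of counts that are uniform over congruence
classes comes from \cite{NS}. As in \cite{GN}, we then pass to vectors by bounding
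the fibres of the orbit map. Two obstacles are specific to our problem. First, the
constants in Theorem \ref{th:equi} are attached to a single lattice, so applying it
to each $\Gamma(q)$ gives no level of distribution. Section \ref{sec:cong} shows that
uniformity in $q$ follows from the case $q=1$. Second, alternative (ii) does occur.
For Theorems \ref{th:main} and \ref{th:orbit} we avoid it by a choice of scale. For
Theorem \ref{th:count} we sift out the small primes using $\Gamma$, and the large
ones using the orthogonal group of a nearby integral form. A distinction between
generic and nearly periodic orbits also appears in the work of Sarnak and Ubis
\cite{SU} on horocycles at prime and almost prime times.

\section{Equidistribution in congruence classes}\label{sec:cong}

We fix a compact set $\cK\subset G$ which contains $g$ and the supports of all the
test functions $\psi$ used below, and which is so large that
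\begin{equation}\label{eq:nondiv}
|\{s\in B:\ a_tu_sg\notin\cK\Gamma\}|\le1/4\quad\hbox{for all } t\ge0.
\end{equation}
This is possible by quantitative nondivergence \cite[Th.~5.2]{KM2}. Its hypothesis
holds because $\sup_{s\in B}\|a_tu_sv\|\gg\|v\|$ in every exterior power of $\RR^n$.
Indeed, for $v\ne0$ the span of the $u_sv$ contains a nonzero $\{u_s\}$-fixed vector,
and such a vector is not contracted by $a_t$.

Put $\delta=1/(8AC_1)$, where $C_1\ge1$ is the exponent in Lemma \ref{l:periodic}
below, whose proof is independent of this section. We call $g_1\in G$
\emph{$\tau$-generic} if $g_1\in\cK\Gamma$ and there is no $y\in X$ with
$$
\vol(Hy)\le e^{\delta\tau}\quad\hbox{and}\quad d(g_1\Gamma,y)\le e^{-\tau/A}.
$$
For a smooth $\psi\ge0$ on $G$, supported in $\cK$, we give $\gamma\in\Gamma$ the
weight
$$
W_{\tau,g_1}(\gamma)=\int_B\psi(a_\tau u_sg_1\gamma)\,ds.
$$

\begin{theorem}\label{th:cong}
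There is $\theta_1>0$ such that for all large $\tau$, every $\tau$-generic $g_1$,
every $q\ge1$ and every $\mathcal S\subset\SL_n(\ZZ/q)$,
$$
\sum_{\gamma\bmod q\,\in\,\mathcal S}W_{\tau,g_1}(\gamma)
=\frac{|\mathcal S|}{|\SL_n(\ZZ/q)|}\int_G\psi
+O\left(q^{2n^2}\|\psi\|_ke^{-\theta_1\tau}\right).
$$
\end{theorem}

This is an effective counterpart of Furstenberg's principle \cite{Fu} that
equidistribution lifts to ergodic compact extensions. The extra average in the proof
is a device of Venkatesh \cite{Ve}.

\begin{proof}
Put $E=e^{\kappa\delta\tau}\le e^\tau$. Theorem \ref{th:equi}(i) holds at $g_1\Gamma$
and time $\tau$, with $R^{-\kappa}=E^{-1}$. Applied to
$h\Gamma\mapsto\sum_\gamma\psi(h\gamma)$, it gives the case $q=1$. Let
$J=|\SL_n(\ZZ/q)|\le q^{n^2}$. It now suffices to show that the total weights of any
two classes $c,c'$ modulo $q$ differ by $O(J^{1/2}\|\psi\|_ke^{-\theta_1\tau})$.

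This difference is $\mu(\varphi)$, where $\mu$ is the image of $(B,ds)$ under
$s\mapsto a_\tau u_sg_1\Gamma(q)$, and
$$
\varphi(h\Gamma(q))=\sum_{\gamma\equiv c}\psi(h\gamma)-\sum_{\gamma\equiv c'}\psi(h\gamma).
$$
By unfolding, $\varphi$ has mean zero on $G/\Gamma(q)$. The sums have boundedly many
nonzero terms, so $\|\varphi\|_k\ll\|\psi\|_k$.

Let $v_\rho=u_{(\rho,0,\dots,0)}$. Since $v_\rho a_\tau=a_\tau v_{e^{-\tau}\rho}$,
every bounded continuous $F$ satisfies
\begin{equation}\label{eq:almost}
|\mu(F\circ v_\rho)-\mu(F)|\ll|\rho|e^{-\tau}\|F\|_0.
\end{equation}
The function $\Tr F(x)=\sum_{\gamma\in\Gamma/\Gamma(q)}F(x\gamma)$ descends to $X$.
Its mean is $J$ times that of $F$, and $\Tr F\ge F$ when $F\ge0$. For $1\le L\le E$,
let $\Phi=L^{-1}\int_0^L\varphi\circ v_\rho\,d\rho$. By \eqref{eq:almost},
$\mu(\varphi)=\mu(\Phi)+O(Le^{-\tau}\|\varphi\|_0)$. The Cauchy--Schwarz inequality
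and another use of \eqref{eq:almost} give
\begin{align*}
\mu(\Phi)^2&\le\mu\left(\Tr(\Phi^2)\right)\\
&=\frac1{L^2}\int_0^L\!\!\int_0^L
\mu\left(\Tr(\varphi\cdot(\varphi\circ v_{\rho-\rho'}))\right)d\rho\,d\rho'
+O(JLe^{-\tau}\|\varphi\|_0^2).
\end{align*}
The function inside $\mu$ lives on $X$ and is supported in $\cK\Gamma$. Since
$\|\mathrm{Ad}(v_\rho)\|\ll L^4$ for $|\rho|\le L$, its $\|\cdot\|_k$-norm is
$O(JL^{4k}\|\varphi\|_k^2)$. We replace $\mu$ by the Haar measure using Theorem
\ref{th:equi}(i), and bound the resulting mean by \eqref{eq:mixG}. This yields
$$
\mu(\varphi)^2\ll J\|\psi\|_k^2\left(L^{-\theta}+L^{4k}E^{-1}\right).
$$
The choice $L=E^{1/(4k+1)}$ proves the theorem with
$\theta_1=\kappa\delta\theta/(8k+2)$.
\end{proof}

Let $e_n$ be the last standard basis vector, and let $f_0(\gamma)$ be the product of
the coordinates of $\gamma e_n$. Let $f$ be as in Theorem \ref{th:orbit}; this
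includes $f=f_0$.

\begin{proposition}\label{p:sieve}
There are $c_0,C_0>0$, with $c_0\le\theta_1/(4n^2+2)$, such that for all large $\tau$
and every $\tau$-generic $g_1$, the $\gamma$ for which $f(\gamma)$ has no prime factor
less than $z_0=e^{c_0\tau}$ have total $W_{\tau,g_1}$-weight at least
$$
\Pi\int_G\psi-O\left(\|\psi\|_ke^{-\theta_1\tau/2}\right).
$$
Here $\Pi\gg\tau^{-C_0}$ in general, and $\Pi\gg\tau^{-n}$ if $f=f_0$.
\end{proposition}

\begin{proof}
Let $\beta_p<1$ be the proportion of zeros of $f$ in $\SL_n(\FF_p)$. The variety
$\SL_n$ is geometrically irreducible of degree $n$, so by B\'ezout's theorem there
are at most $n\deg(f)p^{n^2-2}$ such zeros. Hence
$\beta_p\le\min(C_0/p,1-1/C_0)$ with $C_0=C_0(n,\deg f)$. For $f_0$ we have
$$
\beta_p=1-\frac{(p-1)^n}{p^n-1}=\frac np+O(p^{-2}).
$$
Apply the lower weights of Lemma \ref{l:sieve} to the primes less than $z_0$, and
evaluate the weight of $\{\gamma:d\,|\,f(\gamma)\}$ by Theorem \ref{th:cong}. We get
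the main term with $\Pi=\frac12\prod_{p<z_0}(1-\beta_p)$, and the error
$O(z_0^{\sigma(2n^2+1)}\|\psi\|_ke^{-\theta_1\tau})$. Take
$c_0=\theta_1/(\sigma(4n^2+2))$. The bounds on $\Pi$ follow from Mertens' theorem.
\end{proof}

\section{Almost prime solutions and dense orbits}\label{sec:dense}

We begin by locating generic points on the orbit of $g\Gamma$. The next statement is
related to the avoidance principle of \cite[\S4]{LMWY}. It also records how close to a
periodic orbit $g\Gamma$ must be when the generic points appear late.

\begin{proposition}\label{p:scale}
For every large $t$, at least one of the following holds.
\begin{enumerate}
\item[(a)] The element $g$ is $t$-generic. In this case we put $\tau=t$.
\item[(b)] There is $\tau\le t$ such that $a_{t-\tau}u_sg$ is $\tau$-generic for all
$s$ in a subset of $B$ of measure at least $1/2$, and $g=\exp(w)g'$ with
$$
\vol(Hg'\Gamma)\le e^\tau\quad\hbox{and}\quad\|w\|\le e^{2(\tau-t)}.
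$$
\end{enumerate}
The choices can be made so that $\tau\to\infty$ as $t\to\infty$, and $\tau\ge t/2$ for
an unbounded set of $t$.
\end{proposition}

\begin{proof}
We first note that for every real quadratic form $P\notin\RR Q_0$ and every $\nu>0$,
\begin{equation}\label{eq:remez}
\left|\{s\in3B:\ |P(u_{-s}e_n)|\le\nu\dist(P,\RR Q_0)\}\right|\ll\nu^{1/4}.
\end{equation}
Indeed, the vectors $u_{-s}e_n$ are all the zeros of $Q_0$ with last coordinate $1$.
So $P\mapsto P(u_{-s}e_n)$ is a linear map with kernel $\RR Q_0$ into the polynomials
of degree at most $4$, and \eqref{eq:remez} is the Remez inequality.

Suppose that (a) fails. The traceless matrices that are self-adjoint for $Q_0$ form a
complement to the Lie algebra of $H$. Hence $g=\exp(w)g'$, where $w$ is such a matrix
and
\begin{equation}\label{eq:near}
V:=\vol(Hg'\Gamma)\le e^{\delta t},\qquad\eta:=\|w\|\ll e^{-t/A}.
\end{equation}
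We have $\eta>0$ because $Q$ is irrational, and the form $P=Q_0\circ\exp(w)$ satisfies
$\dist(P,\RR Q_0)\asymp\eta$. Let $\tau$ be the least real number for which
\begin{equation}\label{eq:tau}
V\le e^{2\delta\tau}\quad\hbox{and}\quad\rho:=\eta e^{2(t-\tau)}\le e^{-\tau/(2A)}.
\end{equation}
One of these two inequalities is an equality, and $\tau\le t$ by \eqref{eq:near}.
Suppose $\tau$ stayed bounded above along a sequence $t\to\infty$. By Lemma
\ref{l:periodic}(ii) below, the forms $Q_{g'}$ would lie on finitely many rational
lines, and so would their limit $Q$. Thus $\tau\to\infty$, and the two bounds in (b)
follow from \eqref{eq:tau}.

Write $h=a_{t-\tau}u_s$. By \eqref{eq:nondiv} and \eqref{eq:remez}, for $s$ in a subset
of $B$ of measure at least $1/2$ we have $|P(u_{-s}e_n)|\gg\eta$, and
$b=hg\gamma\in\cK$ for some $\gamma\in\Gamma$. We claim that $b$, and hence $hg$, is
$\tau$-generic.

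Let $b'=hg'\gamma$. Then $bb'^{-1}=h\exp(w)h^{-1}$, so $\|b-b'\|\ll\rho$. At the bounded
vector $b'^{-1}e_n$ the form $Q_{b'}$ vanishes, while $Q_b$ takes the value
$P(h^{-1}e_n)=e^{2(t-\tau)}P(u_{-s}e_n)$. Therefore
\begin{equation}\label{eq:sep}
\|Q_b-Q_{b'}\|\asymp\rho.
\end{equation}
If the claim fails, there is $b''\in G$ with $\vol(Hb''\Gamma)\le e^{\delta\tau}$ and
$\|b-b''\|\ll e^{-\tau/A}$. Then $\|Q_{b'}-Q_{b''}\|\ll e^{-\tau/(2A)}$. These two forms
have norm $\asymp1$. By Lemma \ref{l:periodic}(ii), they are multiples of integral
forms of norms $O(e^{2\delta C_1\tau})$ and $O(e^{\delta C_1\tau})$. If they were not
proportional, we would have
$$
\|Q_{b'}-Q_{b''}\|\gg\|Q_{b'}\wedge Q_{b''}\|\gg e^{-3\delta C_1\tau}=e^{-3\tau/(8A)},
$$
which is impossible for large $\tau$. So they are proportional. They are also close
and have the same determinant, so they are equal. Thus $b''b'^{-1}$ is an element of
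$\SO(Q_0)$ near the identity, and it lies in $H$. It follows that
$V\le e^{\delta\tau}$ and, by \eqref{eq:sep}, that $\rho\ll e^{-\tau/A}$. Then both
inequalities in \eqref{eq:tau} are strict, a contradiction.

It remains to find large $t$ with $\tau\ge t/2$. This inequality holds in case (a).
It holds in case (b) if $\eta\ge e^{-t}$, because $\eta\le e^{2(\tau-t)}$. If
$\eta<e^{-t}$, we replace $t$ by the larger number $\log(1/\eta)$. Then
\eqref{eq:near} still holds with the same $g'$, and we repeat the construction.
\end{proof}

The proof used the second part of the following lemma. The first part is the
thickening argument of \cite{KM1}, with the dependence on the volume recorded. The
second is a form of the comparison between volume and discriminant in
\cite[\S17]{EMV}.

\begin{lemma}\label{l:periodic}
Let $g'$ lie in a fixed compact subset of $G$, and let $V=\vol(Hg'\Gamma)$ be finite.
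\begin{enumerate}
\item[(i)] Let $\Delta\subset H\cap g'\Gamma g'^{-1}$ be a congruence lattice, and let
$\varphi$ be a smooth function on $H/\Delta$ with mean $\bar\varphi$. For smooth
$\omega$ supported in $3B$, $t\ge0$ and $0<\zeta<1$,
$$
\int\omega(s)(\varphi(a_tu_s\Delta)-\bar\varphi)\,ds\ll\|\varphi\|_k
\left(\zeta\|\omega\|_{L^1}+\vol(H/\Delta)\zeta^{-C}\|\omega\|_{C^k}e^{-\theta t}\right).
$$
\item[(ii)] The form $Q_{g'}$ is a multiple of a form $Q'$ with integral matrix and
$\|Q'\|\ll V^{C_1}$, where $C_1=C_1(n)\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may assume that $\bar\varphi=0$. Let $H^-$ be the parabolic subgroup of those
$h\in H$ for which $a_tha_{-t}$, $t\ge0$, is bounded. In the coordinates $hu_s$, with
$h\in H^-$, the Haar measure of $H$ is the product of a left Haar measure on $H^-$ and
$ds$. Choose a smooth probability density $\alpha$ on $H^-$, supported within $\zeta$
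of the identity, with $\|\alpha\|_{C^k}\ll\zeta^{-C}$. Put
$\Xi(hu_s)=\alpha(h)\omega(s)$. For $h\in\supp\alpha$, the element $a_tha_{-t}$ is
within $O(\zeta)$ of the identity. So our integral equals
$$
\int_H\Xi(h)\varphi(a_th\Delta)\,dh+O(\zeta\|\varphi\|_1\|\omega\|_{L^1}).
$$
The first term is $\vol(H/\Delta)\langle\varphi\circ a_t,\tilde\Xi\rangle$, where
$\tilde\Xi$ is the sum of the right $\Delta$-translates of $\Xi$. Since
$\Delta\subset g'\Gamma g'^{-1}$, boundedly many of these are nonzero at any point, and
$\|\tilde\Xi\|_k\ll\zeta^{-C}\|\omega\|_{C^k}$. Now apply \eqref{eq:mixH}.

(ii) Note that $V\gg1$. Apply (i) with $\Delta=H\cap g'\Gamma g'^{-1}$, a fixed nonzero
$\omega\ge0$, and the sum $\varphi$ of the $\Delta$-translates of a fixed nonnegative
bump function on $H$. Then $\|\varphi\|_k\ll1$ and $\bar\varphi\asymp V^{-1}$. Let
$\zeta$ be a small multiple of $V^{-1}$, and let $e^t$ be a large multiple of $V^{C_2}$,
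where $C_2=C_2(n)\ge2$ is large. Then the main term dominates. Hence for all $s$ in a
set $S\subset3B$ of measure $\gg V^{-1}$ we have $a_tu_s=b_sh_s$, with $b_s$ bounded and
$h_s\in\Delta$.

Suppose that a form $P\notin\RR Q_0$ is preserved by all these $h_s$. We may assume
that $\|P\|=\dist(P,\RR Q_0)=1$. For $s\in S$,
$$
P(u_{-s}e_n)=e^{-2t}P(h_s^{-1}b_s^{-1}e_n)=e^{-2t}P(b_s^{-1}e_n)\ll e^{-2t}.
$$
By \eqref{eq:remez}, $V^{-1}\ll e^{-t/2}$, which contradicts the choice of $t$. Thus the
only forms preserved by all the integral matrices $g'^{-1}h_sg'$ are the multiples of
$Q_{g'}$. These matrices have norm $O(V^{C_2})$, and Cramer's rule gives $Q'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:orbit}]
Write $Q^*=Q_{g_0}$ with $g_0\in G$. By Proposition \ref{p:scale}, there are
arbitrarily large $t$ for which some $g_1=a_{t-\tau}u_sg$ is $\tau$-generic, with
$s\in B$ and $t/2\le\tau\le t$. Put $\varepsilon=\theta_1/(16(n^2+k))$ and
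$\zeta=e^{-2\varepsilon t}$. Choose $\psi\ge0$ supported within $\zeta$ of $g_0$, with
$\int\psi\gg\zeta^{n^2}$ and $\|\psi\|_k\ll\zeta^{-k}$. For large $t$, the lower bound in
Proposition \ref{p:sieve} is positive. Since
\begin{equation}\label{eq:compose}
a_\tau u_{s'}\cdot a_{t-\tau}u_s=a_tu_{s+e^{\tau-t}s'},
\end{equation}
we obtain $\gamma\in\Gamma$ such that $f(\gamma)$ has no prime factor less than
$e^{c_0t/2}$ and
\begin{equation}\label{eq:hit}
a_tu_sg\gamma\in\supp\psi\quad\hbox{for some } s\in3B.
\end{equation}
It follows that $\|\gamma\|\asymp e^t$, and so $\Omega(f(\gamma))\le2\deg(f)/c_0+1$ for
large $t$. Finally, $Q\circ\gamma=Q_{a_tu_sg\gamma}=Q^*+O(\zeta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We first describe the vector $x=\gamma e_n$ when \eqref{eq:hit} holds. If the last
coordinate of every $v\in(\supp\psi)e_n$ lies in $[1/2,2]$, then for one such $v$,
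\begin{equation}\label{eq:direction}
x=g^{-1}u_{-s}a_{-t}v=e^tv_n\,g^{-1}u_{-s}e_n+O(1).
\end{equation}
In particular $\|x\|\asymp e^t$. If $Q$ has a positive zero, Witt's theorem allows us to
choose $g$ so that this zero is $g^{-1}e_n$. After replacing $g$ by $a_Lg$ with a large
fixed $L$, the vector $g^{-1}u_{-s}e_n$ is positive for all $s\in3B$. Then $x$ is
positive for large $t$.

For $n=3$, the theorem now follows from the preceding proof, with $f=f_0$ and
$g_0e_3=(\xi/2,0,1)$.

Let $n\ge4$. We order the variables so that $Q$ does not vanish identically on the
plane $\mathcal E=\langle e_1,e_2\rangle$. For $b\in\RR^{n-2}$, consider the ternary form
$Q^b(y)=Q(y_1,y_2,y_3b)$. Its determinant is a quadratic form in $b$, and it is not
identically zero. Indeed, if $Q|_{\mathcal E}$ has rank two, then $\mathcal E$ and an
anisotropic vector in $\mathcal E^\perp$ span a nondegenerate space. If it has rank one,
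the same holds with any vector not orthogonal to its radical.

Every nonempty open piece of the real cone $\{Q=0\}$ is Zariski dense in that
irreducible quadric, and $\det Q^b$, which involves only $n-2$ variables, is not a
multiple of $Q$. So $Q$ has a zero $(z_1,z_2,b_0)$ with no vanishing coordinate and with
$\det Q^{b_0}\ne0$. We take it positive if $Q$ has a positive zero. For all $b$ in an
open cone around $b_0$, the form $Q^b$ is then nondegenerate and indefinite. In the
positive case, $b$ is positive and $Q^b$ has a positive zero.

By the prime number theorem, the vectors in this cone whose coordinates are primes up
to sign are Zariski dense in $\RR^{n-2}$. For one of them $Q^b$ is irrational.
Otherwise, scale $Q$ so that a coefficient of $Q|_{\mathcal E}$ equals $1$. All these
$Q^b$ are then rational. They determine $Q$ through rational linear equations, so $Q$ is
rational, a contradiction. We apply the ternary case to this $Q^b$ and put
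$x=(y_1,y_2,y_3b)$. This gives the theorem for every $n$, with $r+1$ and
$\varepsilon/2$ in place of the ternary constants.
\end{proof}

\section{The number of almost prime solutions}\label{sec:count}

Fix a nonzero $\psi\ge0$ such that $Q_0(v)\in I$ and $v_n\in[1/2,2]$ for all
$v\in(\supp\psi)e_n$. If $Q$ has a positive zero, choose $g$ as in the proof of Theorem
\ref{th:main}. Fix a smooth $\omega\ge0$ supported in $3B$ with $\omega\ge1$ on $2B$, and
put
$$
W(\gamma)=\int\omega(s)\psi(a_tu_sg\gamma)\,ds.
$$
By \eqref{eq:compose}, for $\tau\le t$ we have
\begin{equation}\label{eq:dominate}
W\ge W_{t,g}\quad\hbox{and}\quad W\ge\int_BW_{\tau,a_{t-\tau}u_sg}\,ds.
\end{equation}
Theorem \ref{th:count} will be deduced from its counterpart in the group.

\begin{theorem}\label{th:group}
There is $r=r(n)$ such that for all large $t$,
$$
\sum_{\gamma\in\Gamma:\ \Omega(f_0(\gamma))\le r}W(\gamma)\gg t^{-n}.
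$$
\end{theorem}

\begin{proof}
Let $\tau$ be given by Proposition \ref{p:scale}, and let $z_0=e^{c_0\tau}$ be as in
Proposition \ref{p:sieve} for $f_0$. Let $\varepsilon_1=\varepsilon_1(n)\in(0,1)$ be a
constant to be chosen in Step 2. If $\tau\ge\varepsilon_1t$, then Proposition
\ref{p:sieve} and \eqref{eq:dominate} give the result with $r=n/(c_0\varepsilon_1)+1$,
because $|f_0|\ll e^{nt}$ on the support of $W$.

From now on $\tau<\varepsilon_1t$, so we are in case (b). Let $Q'$ be the integral form
attached to $g'$ by Lemma \ref{l:periodic}(ii). Put
$$
D=\det Q',\qquad m(\gamma)=Q'(\gamma e_n),\qquad
N=\prod_{p|D\ \mathrm{or}\ p\le p_0}p,
$$
where $p_0\ge10n$ is a large constant depending only on $n$. We have
$\|Q'\|\ll e^{C_1\tau}$ and $N\ll|D|\ll e^{nC_1\tau}$. In particular, $N$ has at most
$nC_1/c_0+1$ prime factors $p\ge z_0$. If $W(\gamma)>0$, then
$Q_{g'}(\gamma e_n)=Q(\gamma e_n)+O(\|w\|e^{2t})\ll e^{2\tau}$, and so
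\begin{equation}\label{eq:m}
|m(\gamma)|\ll e^{(C_1+2)\tau}.
\end{equation}
Let $K=\lceil(n+1)/c_0\rceil$, and let $\Theta_0$ be the indicator function of the set
of $\gamma\in\Gamma$ such that
\begin{enumerate}
\item[(1)] $-Dm(\gamma)$ is not the square of an integer (so $m(\gamma)\ne0$),
\item[(2)] $p\nmid f_0(\gamma)$ for all primes $p\,|\,N$ with $p<z_0$,
\item[(3)] $p^K$ divides no coordinate of $\gamma e_n$, for all primes $p\,|\,N$ with
$p\ge z_0$.
\end{enumerate}
Let $S(z)$ be the sum of $W(\gamma)\Theta_0(\gamma)$ over those $\gamma$ for which
$f_0(\gamma)$ has no prime factor $p<z$ with $p\nmid N$.

\smallskip
\emph{Step 1: the small primes.} We show that
\begin{equation}\label{eq:small}
S(z_0)\gg\tau^{-n}.
\end{equation}
By \eqref{eq:dominate} and Proposition \ref{p:sieve}, it is enough to prove that the
$\gamma$ violating (1) or (3) have $W_{\tau,g_1}$-weight $o(\tau^{-n})$, uniformly over
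$\tau$-generic $g_1$. Recall that $\tau\to\infty$.

Let $q$ be the product of the $\lceil\sqrt\tau\rceil$ smallest primes not dividing $N$.
Since $N$ has $O(\tau)$ prime factors, these primes are at most $\tau^2$, and
$q=e^{o(\tau)}$. Modulo each of them, $Q'$ takes every value $p^{n-1}(1+O(1/p))$ times.
So $-DQ'(x)$ is a square or zero for at most $3/4$ of the nonzero $x\in\FF_p^n$. By
Theorem \ref{th:cong}, condition (1) fails with weight
$O((3/4)^{\sqrt\tau}+e^{-\theta_1\tau/2})$.

For (3), write $g_1=b\gamma_1^{-1}$ with $b\in\cK$ and $\gamma_1\in\Gamma$. On the
support of $W_{\tau,g_1}$ we have $\|\gamma_1^{-1}\gamma\|\ll e^\tau$. Hence any $n$ of
the vectors $\gamma e_n$ have determinant $O(e^{n\tau})$. If their $i$-th coordinates
are all divisible by $p^K\ge e^{(n+1)\tau}$, this determinant vanishes. So for given $p$
and $i$, the vectors violating (3) lie in one rational hyperplane. Reducing that
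hyperplane modulo a prime in $[z_0,2z_0]$, we see from Theorem \ref{th:cong} that their
weight is
$$
\ll z_0^{-1}+z_0^{2n^2}e^{-\theta_1\tau}\ll z_0^{-1}.
$$
There are $O(1)$ pairs $(p,i)$, and \eqref{eq:small} follows.

\smallskip
\emph{Step 2: the large primes.} Let $\Gamma'$ be the kernel of the spinor norm on
$\SO(Q')(\ZZ)$. It is the image of the stabiliser of $\ZZ^n$ in $\Spin(Q')(\QQ)$. For
$p\nmid N$, let $L_p$ be the image of $\Spin(Q')(\FF_p)$ in $\SL_n(\FF_p)$. Let
$\beta_p(\gamma)$ be the proportion of the vectors in the orbit $L_p\gamma e_n$ that have
a vanishing coordinate.

Put $\Gamma'(q)=\Gamma'\cap\Gamma(q)$. For a left $\Gamma'(q)$-invariant function
$\Theta$ on $\Gamma$, let $\Theta^\natural(\gamma)$ be the average of
$\Theta(\gamma'\gamma)$ over $\gamma'\in\Gamma'/\Gamma'(q)$.

Let $d$ be square-free and coprime to $N$. By strong approximation for $\Spin(Q')$
\cite[Th.~7.12]{PR} and Hensel's lemma, the image of $\Gamma'$ modulo $N^Kd$ is the
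direct product of its image modulo $N^K$ and the groups $L_p$ with $p\,|\,d$. Condition
(1) is $\Gamma'$-invariant, while (2) and (3) depend only on $\gamma$ modulo $N^K$. So
Lemma \ref{l:invariance} below, with $q=N^Kd$, gives
$$
\sum_{\gamma:\ d|f_0(\gamma)}W(\gamma)\Theta_0(\gamma)
=\sum_\gamma W(\gamma)\Theta_0^\natural(\gamma)\prod_{p|d}\beta_p(\gamma)
+O\left((N^Kd)^{n^2}e^{C\tau-\theta_2t}\right).
$$
We sum this against the weights of Lemma \ref{l:sieve}, with $C_0=5n$. The weights do
not depend on $\gamma$, and by Lemma \ref{l:local} below the main term can be estimated
for each $\gamma$ separately. Set
$$
M(z)=\sum_\gamma W(\gamma)\Theta_0^\natural(\gamma)
\prod_{p<z,\ p\nmid N}(1-\beta_p(\gamma)).
$$
For $2\le z\le z_1:=e^{c_1t}$ we obtain
$$
\tfrac12M(z)-\mathcal R\le S(z)\le2M(z)+\mathcal R,\qquad
\mathcal R\ll z_1^{\sigma(n^2+1)}N^{Kn^2}e^{C\tau-\theta_2t}.
$$
We choose $c_1$, and then $\varepsilon_1\le c_1/c_0$, so small in terms of $n$ that
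$\mathcal R\ll e^{-\theta_2t/2}$. Then $z_0\le z_1$, and \eqref{eq:small} gives
$M(z_0)\gg\tau^{-n}$. Every $\gamma$ contributing to $M(z)$ satisfies (1), so Lemma
\ref{l:local} gives $M(z_1)\gg(\tau/t)^nM(z_0)\gg t^{-n}$. Therefore
$S(z_1)\gg t^{-n}$.

Finally, let $\gamma$ contribute to $S(z_1)$. Then $f_0(\gamma)$ is odd by (2), hence
nonzero. It has at most $n/c_1+1$ prime factors not dividing $N$. By (2) and (3), it has
at most $nK(nC_1/c_0+1)$ prime factors dividing $N$. Both counts include multiplicity
and depend only on $n$.
\end{proof}

Two lemmas were left over in this argument. We keep its notation. The first says that
the weight $W$ is nearly invariant under $\Gamma'$ in congruence classes.

\begin{lemma}\label{l:invariance}
There is $\theta_2>0$ such that for every $q\ge1$ and every left
$\Gamma'(q)$-invariant function $\Theta:\Gamma\to[0,1]$,
$$
\sum_\gamma W(\gamma)\left(\Theta(\gamma)-\Theta^\natural(\gamma)\right)
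\ll q^{n^2}e^{C\tau-\theta_2t}.
$$
\end{lemma}

\begin{proof}
The group $\Delta=g'\Gamma'(q)g'^{-1}$ is a congruence lattice in $H$. The spinor norm of
an element of $\SO(Q')(\ZZ)$ has even valuation at every prime $p\nmid2D$
\cite[92:5]{OM}. Hence $\Gamma'$ has index at most $4|D|$ in $\SO(Q')(\ZZ)$, and
$$
\vol(H/\Delta)\le4|D|\,q^{n^2}\vol(Hg'\Gamma)\ll q^{n^2}e^{C\tau}.
$$
Write $a_tu_sg=E_sa_tu_sg'$, where $E_s=a_tu_s\exp(w)u_{-s}a_{-t}$. Conjugation by $a_t$
multiplies matrix entries by at most $e^{2t}$, and $\|w\|\le e^{2(\tau-t)}$. So
$E_s^{\pm1}$ and their first derivatives in $s$ are $O(e^{2\tau})$ on $3B$. The sum in
the lemma equals $\int\omega(s)\varphi_s(a_tu_s\Delta)\,ds$, where
$$
\varphi_s(h\Delta)=\sum_\gamma\left(\Theta(\gamma)-\Theta^\natural(\gamma)\right)
\psi(E_shg'\gamma).
$$
This is a well-defined function on $H/\Delta$. It has mean zero, because its right
translates by the finite group $g'\Gamma'g'^{-1}/\Delta$ add up to zero. The sum has
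boundedly many nonzero terms at each point, so
$$
\|\varphi_s\|_k\ll e^{4k\tau}\quad\hbox{and}\quad
\|\varphi_s-\varphi_{s'}\|_0\ll e^{4\tau}|s-s'|.
$$
Split $\omega$ into $O(\zeta^{2-n})$ nonnegative pieces, each of $C^k$-norm
$O(\zeta^{-k})$ and with support of diameter at most $\zeta$. On each piece, replace the
subscript of $\varphi_s$ by a fixed point of the support, and apply Lemma
\ref{l:periodic}(i). The total is
$$
\ll e^{4k\tau}\left(\zeta+\vol(H/\Delta)\zeta^{-C_3}e^{-\theta t}\right)
$$
with $C_3=C_3(n)$. Take $\zeta=e^{-\theta_2t}$, where $\theta_2=\theta/(C_3+1)$.
\end{proof}

\begin{lemma}\label{l:local}
For all $p\nmid N$ and all $\gamma$, we have $\beta_p(\gamma)\le5n/p\le1/2$. If
$W(\gamma)>0$ and $-Dm(\gamma)$ is not a square, then for all $z\ge z_0$,
$$
\prod_{z_0\le p<z,\ p\nmid N}(1-\beta_p(\gamma))\gg
\left(\frac{\log z_0}{\log z}\right)^n.
$$
\end{lemma}

\begin{proof}
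Write $m=m(\gamma)$, and let $Z_p$ be the set of nonzero $x\in\FF_p^n$ with $Q'(x)=m$.
Then $|Z_p|=p^{n-1}(1+O(1/p))$. By Witt's theorem, $\SO(Q')(\FF_p)$ is transitive on
$Z_p$. Its subgroup $L_p$ is the kernel of the spinor norm and has index two. The
restriction $Q'_i$ of $Q'$ to $\{x_i=0\}$ has rank at least $n-2\ge1$ modulo $p$, so at
most $2p^{n-2}$ points of $Z_p$ have $x_i=0$. This proves the first assertion.

Suppose that $p\nmid m$. For $x\in Z_p$, the space $x^\perp$ is nondegenerate of
dimension at least two. So the stabiliser of $x$ contains an element of nontrivial
spinor norm, and $L_p$ is transitive on $Z_p$. If $Q'_i$ has rank at least two modulo
$p$, then $p^{n-2}(1+O(1/p))$ points of $Z_p$ have $x_i=0$. This is always the case for
$n\ge4$, and it is the case for $n=3$ when $p\nmid\det Q'_i$.

If $n=3$ and $\det Q'_i=0$, then $Q'_i=a\ell^2$ with $a\in\ZZ$ and $\ell$ a primitive
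integral linear form. Taking $\ell$ as a coordinate shows that $D=-ab^2$ with
$b\in\ZZ$. So $p(1+\chi(p))$ points of $Z_p$ have $x_i=0$, where
$\chi=\left(\frac{-4Dm}{\cdot}\right)$. By hypothesis, $\chi$ is a nonprincipal
character modulo $4|Dm|$.

Let $j$ be the number of indices $i$ of this last kind, with $j=0$ if $n\ge4$. We have
shown that
$$
\beta_p(\gamma)\le\frac{n+j\chi(p)}p+O(p^{-2}),
$$
unless $p$ divides $m$ or a nonzero $\det Q'_i$. These integers and $N$ are at most
$z_0^{O(1)}$ in absolute value, by \eqref{eq:m} and the bound on $\|Q'\|$. So they have
$O(1)$ prime factors $p\ge z_0$, and these affect the product only by a bounded factor.

By Mertens' theorem, it remains to bound $\sum_{z_0\le p<z}\chi(p)/p$ from above by a
constant. Up to $O(1)$, this sum equals
$$
\log L\left(1+\frac1{\log z},\chi\right)-\log L\left(1+\frac1{\log z_0},\chi\right)
=\int_{1+1/\log z}^{1+1/\log z_0}-\frac{L'}{L}(u,\chi)\,du.
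$$
By the partial fraction expansion of $L'/L$ \cite[Ch.~14]{Da}, the integrand is at most
an absolute constant times $\log(4|Dm|)\ll\log z_0$. This gives the required bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:count}]
Let $W(\gamma)>0$ and $x=\gamma e_n$. Then $Q(x)\in I$. By \eqref{eq:direction} we have
$\|x\|\le C'e^t$ for a constant $C'$ independent of $t$, and $x$ is positive if $Q$ has a
positive zero. We claim that
$$
\sum_{\gamma:\ \gamma e_n=x}W(\gamma)\ll e^{-(n-2)t}.
$$
For each $s$, boundedly many $\gamma$ satisfy $a_tu_sg\gamma\in\supp\psi$. If one of them
has $\gamma e_n=x$, then $y=gx$ satisfies $y_n\ge e^t/2$ and $\|y'+y_ns\|\ll1$. This
confines $s$ to a ball of radius $O(e^{-t})$, which proves the claim. Theorem
\ref{th:group}, with $t=\log(T/C')$, now yields $\gg e^{(n-2)t}t^{-n}$ distinct vectors
$x$ with the required properties.
\end{proof}

\end{document}
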